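\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\be}{\mathbf e}
\newcommand{\bv}{\mathbf v}
\newcommand{\Bil}{\operatorname{Bil}}

\begin{document}
\title{Amply regular graphs with fixed smallest eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Neumaier determined the strongly regular graphs with fixed smallest eigenvalue and large valency. We extend his theorem to amply regular graphs of arbitrary diameter in which vertices at distance $2$ have at least three common neighbors. The only further graphs are the Johnson graphs, the Grassmann graphs and quotients of the bilinear forms graphs. No regularity is assumed beyond distance $2$.
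\end{abstract}

\section{Introduction}

Graphs are simple, and finite unless stated otherwise. We write $\lambda_{\min}(\Gamma)$ for the smallest adjacency eigenvalue of $\Gamma$, $x\sim y$ for adjacency, $d(x,y)$ for distance, and $\Gamma_1(x)$ for the set of neighbors of $x$.

A non-complete $k$-regular graph on $n$ vertices is \emph{sesqui-regular} with parameters $(n,k,c)$ when each pair of vertices at distance $2$ has $c$ common neighbors. It is \emph{amply regular} with parameters $(n,k,a,c)$ when, in addition, each edge lies in $a$ triangles. Those of diameter $2$ are the connected \emph{strongly regular} graphs.

A \emph{Steiner graph} of degree $\tau$ is the block graph of a Steiner system $S(2,\tau,v)$. It has $c=\tau^2$. A \emph{net} of degree $\tau$ and order $s$ has $s^2$ points and $\tau$ partitions of them into $s$ lines of size $s$, where lines of different partitions meet once. Its collinearity graph is a \emph{Latin square graph} of degree $\tau$, and has $c=\tau(\tau-1)$.

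\begin{thm}[Neumaier \cite{Neu}]\label{thm:neu}
For each $\lambda$, all but finitely many connected strongly regular graphs with smallest eigenvalue at least $-\lambda$ are complete multipartite, Steiner or Latin square graphs.
\end{thm}

The proof depends on the Krein parameters of an association scheme. Two later results obtain part of the conclusion from local regularity alone.

\begin{thm}[{\cite[Theorem 1.5]{KGYY}}]\label{thm:kgyy}
For each integer $\lambda\ge2$ there is $K_1(\lambda)$ such that every connected sesqui-regular graph with parameters $(n,k,c)$, smallest eigenvalue at least $-\lambda$ and $k\ge K_1(\lambda)$ has $c\le\lambda^2(\lambda-1)$ or $n-k-1\le\frac{(\lambda-1)^2}4+1$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{YGRYK}}]
A connected sesqui-regular graph with $c\ge9$, smallest eigenvalue in $[-3,-2)$ and sufficiently large valency is a Steiner graph of degree $3$ or the complement of a disjoint union of cycles.
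\end{thm}

We give a classification that is valid for every $\lambda$ and every $c\ge3$, for amply regular graphs. Three more families appear.
\begin{itemize}
\item The \emph{Johnson graph} $J(N,D)$ consists of the $D$-subsets of an $N$-set, adjacent when they share $D-1$ elements.
\item The \emph{Grassmann graph} $J_q(N,D)$ consists of the $D$-subspaces of $\mathbb F_q^N$, adjacent when they meet in dimension $D-1$.
\item The \emph{bilinear forms graph} $\Bil_q(D\times e)$ consists of the $D\times e$ matrices over $\mathbb F_q$, adjacent when their difference has rank $1$.
\end{itemize}
Call a group $\Lambda$ of automorphisms of a graph $\Delta$ \emph{admissible} if $d(x,\gamma x)\ge5$ for all vertices $x$ and all $\gamma\in\Lambda\setminus\{1\}$. If $\Delta$ is amply regular, then the graph $\Delta/\Lambda$ on the orbits is amply regular with the same $k,a,c$, and its eigenvalues are eigenvalues of $\Delta$.

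\begin{thm}\label{thm:main}
For each integer $\lambda\ge2$ there is $K(\lambda)$ with the following property. If $\Gamma$ is a connected amply regular graph with parameters $(n,k,a,c)$, where $c\ge3$, $k\ge K(\lambda)$ and $\lambda_{\min}(\Gamma)\ge-\lambda$, then $\Gamma$ is one of the following:
\begin{enumerate}
\item a complete multipartite graph;
\item a Steiner graph or a Latin square graph;
\item $J(N,D)$ or $J_q(N,D)$, with $N\ge2D\ge6$;
\item $\Bil_q(D\times e)/\Lambda$, with $e\ge D\ge3$ and $\Lambda$ admissible (possibly trivial).
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
\begin{enumerate}
\item If $\Gamma$ in Theorem \ref{thm:main} has diameter at least $3$, then $c<\lambda+\sqrt\lambda$.
\item Fix a prime power $q$ and $D\ge3$. For large $N$, the graph $J_q(N,D)$ is the only connected amply regular graph with its values of $k$, $a$ and $c$.
\end{enumerate}
\end{cor}

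\begin{re}
The closest earlier work concerns distance-regular graphs. Koolen and Bang \cite{KB} conjectured that, for fixed $\lambda$, all but finitely many geometric distance-regular graphs with smallest eigenvalue $-\lambda$, diameter at least $3$ and $c\ge2$ are Johnson, Grassmann, Hamming or bilinear forms graphs. Lv and Koolen \cite{LK} obtained partial results, using strongly regular subgraphs and the dual Pasch axiom, both of which appear below. Metsch \cite{M95,M99} characterized most Grassmann and bilinear forms graphs by their full intersection arrays, building on \cite{RCS,Spr,Hua}. Gavrilyuk and Koolen \cite{GK} proved a covering theorem for $\Bil_2(D\times e)$ from the local graphs and the intersection numbers up to distance $2$, and pointed out the quotients in (iv).

In a geometric distance-regular graph, all vertices at distance $1$ from a line have the same number of neighbors on it. This comes from the association scheme. An amply regular graph has no such scheme, and establishing this constancy is the main difficulty here.
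\end{re}

\begin{re}
We do not classify the graphs with $c\le2$. For $c=2$ it is not enough to add admissible quotients of Hamming graphs. Take the directed triangles on $N\ge5$ symbols, adjacent when they share an arc. This graph has diameter $3$, smallest eigenvalue at least $-3$ and $(k,a,c)=(3N-9,N-4,2)$. These are the parameters of the Hamming graph $H(3,N-2)$, which has more vertices and no proper admissible quotient. We also do not settle the question of \cite{KGYY} whether $\lambda^2(\lambda-1)$ can be replaced by $\lambda^2$ in Theorem \ref{thm:kgyy} for all sesqui-regular graphs.
\end{re}

Say that $\Gamma$ satisfies $(H_M)$ if it is connected and amply regular, with $3\le c\le M$ and $k\le M(a+1)$. An induced subgraph is \emph{convex} if it contains all common neighbors of any two of its non-adjacent vertices. Theorem \ref{thm:main} reduces to three statements. In each of them $\Gamma$ satisfies $(H_M)$ and $k$ is sufficiently large in terms of $M$.

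\begin{thm}\label{thm:quads}
There is an integer $\tau\ge2$ with $c=\tau^2$ or $c=\tau(\tau-1)$. Any two vertices at distance $2$ lie in a convex subgraph which is a Steiner graph of degree $\tau$ in the first case, and a Latin square graph of degree $\tau$ in the second.
\end{thm}

\begin{thm}\label{thm:steiner}
If $c=\tau^2$, then $\Gamma$ is a Steiner graph or is as in Theorem \ref{thm:main} {\rm(iii)}.
\end{thm}

\begin{thm}\label{thm:net}
If $c=\tau(\tau-1)$, then $\Gamma$ is a Latin square graph or is as in Theorem \ref{thm:main} {\rm(iv)}.
\end{thm}

These are proved in Sections \ref{sec:quads}, \ref{sec:steiner} and \ref{sec:net}, respectively. Theorem \ref{thm:main} and Corollary \ref{cor} are deduced at the end.

\section{Proof of Theorem \ref{thm:quads}}\label{sec:quads}

From now on $\Gamma$ satisfies $(H_M)$, $k$ is large, and $r=a+2$. The constants implied by $O$, $\Omega$ and $\Theta$ depend only on $M$. In particular $k=\Theta(r)$. The phrase \emph{almost all} always means all but $O(\sqrt r)$.

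\subsection{Lines}

We start with the clique argument of Bose and Laskar \cite{BL}.

\begin{lem}\label{lem:lines}
There are an integer $t$ with $2\le t\le M$ and a family of cliques, called \emph{lines}, with the following properties. Each line has $r-O(1)$ vertices. Each edge lies in exactly one line, and each vertex lies on exactly $t$ lines. A vertex off a line has at most $c$ neighbors on it. Moreover, $\lambda_{\min}(\Gamma)=-t$.
\end{lem}
\begin{proof}
A coclique of size $j$ in $\Gamma_1(x)$ gives $k\ge j(a+1)-\binom j2(c-1)$ by inclusion-exclusion. This fails for $j=M+1$. If the coclique is maximal, then also $k\le j(a+1)$. Hence all maximal cocliques of all the graphs $\Gamma_1(x)$ have one size $t\le M$, and $k=tr-O(1)$. We have $t\ge2$, as $\Gamma$ is not complete.

Let the lines be the maximal cliques with at least $r-(t-1)(c-1)$ vertices. Given an edge $xy_1$, take a maximal coclique $\{y_1,\dots,y_t\}$ in $\Gamma_1(x)$. The neighbors of $x$ that are neither equal nor adjacent to any of $y_2,\dots,y_t$ form a clique, and there are at least $a+1-(t-1)(c-1)$ of them. So $xy_1$ lies in a line.

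A vertex off a line is non-adjacent to some vertex of it, so it has at most $c$ neighbors on it. Thus two lines share at most $c$ vertices. They cannot share an edge, since that edge would lie in $2r-O(1)>a$ triangles. Now $k=tr-O(1)$ shows that each vertex is on $t$ lines. Finally, the adjacency matrix is $BB^\top-tI$, where the vertex-line incidence matrix $B$ has more rows than columns.
\end{proof}

We write $xy$ for the line through adjacent vertices $x,y$. Two lines \emph{meet} if they are distinct and share a vertex. For a vertex $x$ and a line $g$, put $\nu_x(g)=|\Gamma_1(x)\cap g|$ if $x\notin g$, and $\nu_x(g)=0$ if $x\in g$. We regard $\nu_x$ as a vector indexed by the lines, so $\|\nu_x\|^2=O(r)$. For a vertex $w$, put $\nu_x[w]=\sum_{g\ni w}\nu_x(g)$. Then
\begin{equation}\label{eq:nu}
\nu_x[w]=\begin{cases}
b_f:=t-1+r-|f|&\text{if $x\sim w$ and $f=xw$},\\
c&\text{if }d(x,w)=2,\\
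0&\text{otherwise}.
\end{cases}
\end{equation}
Note that $b_f=O(1)$ depends only on $f$.

\begin{lem}\label{lem:gram}
If $\phi$ is a real function on a line $f$ with sum zero, then $\|\sum_{y\in f}\phi(y)\nu_y\|^2=O(r)\|\phi\|^2$.
\end{lem}
\begin{proof}
For distinct $y,y'\in f$ we have
\[
(\nu_y,\nu_{y'})=\sum_{z\sim y}\bigl(\nu_{y'}[z]-\nu_{y'}(yz)\bigr).
\]
The vertices $z\in f$ contribute $rb_f+O(1)$. On a line $h\ne f$ through $y$, all but $O(1)$ vertices are at distance $2$ from $y'$, so $h$ contributes $r(c-\nu_{y'}(h))+O(1)$. The numbers $\nu_{y'}(h)$ sum to $\nu_{y'}[y]=b_f$. Hence $(\nu_y,\nu_{y'})=(t-1)cr+O(1)$.

So the Gram matrix of $(\nu_y)_{y\in f}$ differs from a multiple of the all-ones matrix by a matrix with diagonal entries $O(r)$ and other entries $O(1)$. That matrix has operator norm $O(r)$.
\end{proof}

\begin{lem}\label{lem:psi}
For any lines $f,h$ there is an integer $\psi(f,h)=\psi(h,f)\ge0$ such that $\nu_y(h)=\psi(f,h)$ for almost all $y\in f$.
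\end{lem}
\begin{proof}
Put $\psi(f,f)=0$, and let $f\ne h$. Let $Z$ be the set of vertices of $h\setminus f$ with a neighbor on $f$, and let $m=|Z|$. If $m\le\sqrt r$, then $f$ and $h$ are disjoint and are joined by at most $c\sqrt r$ edges, so we take $\psi(f,h)=0$.

Let $m>\sqrt r$. Let $\chi$ be the characteristic vector of the set of lines that meet $h$ in a vertex of $Z$, so $\|\chi\|^2=(t-1)m$. A vertex $y\in f\setminus h$ is at distance $2$ from all but at most $c$ vertices of $Z$. Therefore
\[
m\,\nu_y(h)+(\nu_y,\chi)=\sum_{w\in Z}\nu_y[w]=cm+O(1).
\]
Let $\bar\nu$ be the mean of $\nu_y(h)$ over $f\setminus h$. Put $\phi(y)=\nu_y(h)-\bar\nu$ on $f\setminus h$, and $\phi=0$ on $f\cap h$. Multiply the last equation by $\phi(y)$ and sum over $y\in f\setminus h$. Lemma \ref{lem:gram} and the Cauchy--Schwarz inequality give
\[
m\|\phi\|^2\le O(\sqrt{rm})\|\phi\|+O(\sqrt r)\|\phi\|.
\]
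Thus $\|\phi\|^2=O(r/m)=O(\sqrt r)$. As $\nu_y(h)$ is an integer, we can take $\psi(f,h)$ to be an integer nearest to $\bar\nu$.

The number of edges between $f\setminus h$ and $h\setminus f$ is $(\psi(f,h)-|f\cap h|)r+O(\sqrt r)$. This gives the symmetry.
\end{proof}

Call $f$ and $h$ \emph{linked} if $\psi(f,h)>0$.

\begin{lem}\label{lem:link}
\begin{enumerate}
\item Lines that meet are linked. Each line is linked with $O(r)$ lines.
\item If a vertex $w$ is not on the line $g$, then $\sum_{h\ni w}\psi(g,h)\in\{0,c\}$.
\item $\psi(g,h)<c$ for all lines $g,h$.
\item Let $h$ be a line and $\cX$ a set of $O(r)$ lines. Only $O(r^{3/2})$ pairs $g,g'\in\cX$ meet and have $\psi(h,g)\ne\psi(h,g')$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The first part is clear. For the second, $\sum_{y\in f}\sum_h\nu_y(h)=O(r^2)$, and each $h$ linked with $f$ contributes at least $r/2$.

(ii) Choose $y\in g$ not adjacent to $w$, with $\nu_y(h)=\psi(g,h)$ for all $t$ lines $h$ through $w$. The sum equals $\nu_y[w]$.

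(iii) Otherwise some $w\in h\setminus g$ has $c\ge2$ neighbors on $g$. Then a line through $w$ other than $h$ meets $g$, and the sum in (ii) exceeds $c$.

(iv) The common vertex $w$ of such a pair has $\nu_w(h)\ne\psi(g,h)$ or $\nu_w(h)\ne\psi(g',h)$. Each line of $\cX$ has $O(\sqrt r)$ such exceptional vertices, and each vertex is on $t$ lines.
\end{proof}

\subsection{Clusters}

We next find sets of lines on which all the functions $\psi(h,\cdot)$ are almost constant. We then show that these sets have an exact structure.

\begin{lem}\label{lem:cluster}
For each line $f$ there are $O(1)$ sets $\cQ$ of lines, each containing $f$, which together contain all lines linked with $f$. Each $\cQ$ has $\Theta(r)$ members and the following property. For every line $h$ there is an integer $\omega(h)$, positive if $h\in\cQ$ and zero otherwise, such that
\begin{equation}\label{eq:omega}
\psi(h,g)=\omega(h)\quad\text{for almost all }g\in\cQ.
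\end{equation}
\end{lem}
\begin{proof}
Let $\cR$ be the set of lines linked with $f$, viewed as a graph in which lines are adjacent when they meet. It has $\Theta(r)$ members. By Lemma \ref{lem:link} (ii) and (iii), if $g\in\cR$, then each vertex of $g\setminus f$ is on a second line of $\cR$. So $\cR$ has minimum valency at least $r-O(1)$.

Start with the trivial partition of $\cR$. Suppose that a level set of some $\psi(h,\cdot)$ divides a part into two pieces, each of size at least $r/2$. Then split that part, and repeat. This stops after $O(1)$ steps. All parts have size at least $r/2$, and by Lemma \ref{lem:link} (iv) only $O(r^{3/2})$ edges of $\cR$ join different parts.

Fix a final part $\cX$. For any line $h$, only $O(r^{3/2})$ edges of $\cR$ leave a level set of $\psi(h,\cdot)$ on $\cX$. If the level set has size less than $r/2$, then each member sends out at least $r/2-O(1)$ edges, so its size is $O(\sqrt r)$. There are at most $c$ level sets, and at most one has size at least $r/2$. So $\psi(h,\cdot)$ takes one value $\omega(h)$ on almost all of $\cX$.

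Put $\cQ=\{h:\omega(h)>0\}$. Then $f\in\cQ$. Every $h\in\cR$ meets $\Omega(r)$ lines of some part, so it belongs to the set $\cQ$ of that part. It remains to show that $\cQ$ and $\cX$ differ in $O(\sqrt r)$ lines.

A line of $\cX\setminus\cQ$ meets only $O(\sqrt r)$ lines of $\cX$, so it sends $\Omega(r)$ edges out of $\cX$. Hence $|\cX\setminus\cQ|=O(\sqrt r)$.

Let $\cE$ be the set of lines outside $\cX$ that meet at least $r/(4t)$ lines of $\cX$. Clearly $|\cE|=O(r)$. Counting edges that leave $\cX$ gives $|\cE\cap\cR|=O(\sqrt r)$. The function $\psi(f,\cdot)$ is positive on $\cX$ and zero on $\cE\setminus\cR$, so Lemma \ref{lem:link} (iv) gives $|\cE\setminus\cR|=O(\sqrt r)$.

Suppose that $h\in\cQ\setminus(\cX\cup\cE)$. All but $O(r^{3/2})$ pairs $(y,g)\in h\times\cX$ have $\nu_y(g)=\omega(h)>0$. So almost all $y\in h$ have $\nu_y(g)>0$ for more than $r/4$ lines $g\in\cX$. Each such $g$ meets a line through $y$, so one of the $t$ lines through $y$ belongs to $\cX\cup\cE$. Thus $h$ meets $r-O(\sqrt r)$ lines of $\cX\cup\cE$, and almost all of these are in $\cX$. This puts $h$ in $\cE$, a contradiction. Hence $\cQ\setminus\cX\subseteq\cE$.
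\end{proof}

We call the sets $\cQ$ constructed here, for all lines $f$, \emph{clusters}. We write $Q$ for the union of the lines of $\cQ$.

\begin{lem}\label{lem:weights}
For each cluster $\cQ$ there are integers $\alpha$ and $\tau\ge2$, with $c=\alpha\tau$ and $\alpha\le\tau$, such that $\omega=\alpha$ on $\cQ$ and each vertex of $Q$ lies on exactly $\tau$ lines of $\cQ$. Moreover,
\begin{equation}\label{eq:size}
\alpha|\cQ|=\tau(\tau-1)r+O(\sqrt r).
\end{equation}
\end{lem}
\begin{proof}
Given $w\in Q$, choose $g\in\cQ$ not through $w$, with $\psi(h,g)=\omega(h)$ for all $h\ni w$. Lemma \ref{lem:link} (ii) gives
\begin{equation}\label{eq:sum}
\sum_{h\ni w}\omega(h)=c\qquad\text{for every }w\in Q.
\end{equation}
All but $O(r^{3/2})$ pairs $g,h\in\cQ$ have $\omega(g)=\psi(g,h)=\omega(h)$. So $\omega$ takes one value $\alpha<c$ on almost all of $\cQ$. Put $\tau=c/\alpha$.

Let $h\in\cQ$. For almost all $y\in h$, the other lines of $\cQ$ through $y$ have $\omega=\alpha$, and by \eqref{eq:sum} their number is $n_h=(c-\omega(h))/\alpha$. So $h$ meets $n_hr+O(\sqrt r)$ lines of $\cQ$. If $\omega(h)=\alpha$, then $n_h=\tau-1$, so $\tau\ge2$ is an integer. A line outside $\cQ$ meets only $O(\sqrt r)$ lines of $\cQ$. Grouping the neighbors of $y$ by the lines through $y$, we obtain for almost all $y\in h$
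\[
\sum_{g\in\cQ}\nu_y(g)=n_hr+n_h(\tau-1)r+O(\sqrt r)=n_h\tau r+O(\sqrt r).
\]
The left side is $O(r)$ for every $y$. By \eqref{eq:omega} and Lemma \ref{lem:psi}, its mean over $y\in h$ is $\omega(h)|\cQ|+O(\sqrt r)$. Hence $\omega(h)|\cQ|=n_h\tau r+O(\sqrt r)$.

The case $\omega(h)=\alpha$ is \eqref{eq:size}. For general $h$, comparison with \eqref{eq:size} shows that the integers $(\tau-1)\omega(h)$ and $\alpha n_h=c-\omega(h)$ differ by $O(r^{-1/2})$. So they are equal, and $\omega(h)=\alpha$. Now \eqref{eq:sum} gives exactly $\tau$ lines through each vertex of $Q$. Each line of $\cQ$ meets $(\tau-1)r+O(1)$ others, so \eqref{eq:size} gives $\alpha\le\tau$.
\end{proof}

The next lemma is the first place where we need $c\ge3$ rather than $c\ge2$.

\begin{lem}\label{lem:exact}
\begin{enumerate}
\item Two distinct clusters share at most one line.
\item Distinct lines $g,g'$ of a cluster $\cQ$ have $\psi(g,g')=\alpha$.
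\item A line that contains two vertices of $Q$ belongs to $\cQ$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\cQ\ne\cQ'$ have parameters $\alpha,\tau$ and $\alpha',\tau'$. A line in one but not the other is linked with almost all lines of the first and with $O(\sqrt r)$ lines of the second. So $|\cQ\cap\cQ'|=O(\sqrt r)$.

Suppose that both contain distinct lines $g,g'$. For almost all $w\in g'$, the other lines through $w$ include $\tau-1$ lines of $\cQ$ with $\psi(g,\cdot)=\alpha$ and $\tau'-1$ further lines of $\cQ'$ with $\psi(g,\cdot)=\alpha'$. Lemma \ref{lem:link} (ii) gives
\[
\psi(g,g')+(c-\alpha)+(c-\alpha')\le c.
\]
As $\alpha,\alpha'\le c/2$, this forces $\psi(g,g')=0$ and $\tau=2$. Since $\alpha\le\tau$ and $c\ge3$, we have $\alpha=2$. Then $|\cQ|=r+O(\sqrt r)$, while each of $g,g'$ meets $r-O(1)$ lines of $\cQ$. So $r-O(\sqrt r)$ lines meet both, which contradicts $\psi(g,g')=0$.

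(ii) The lines linked with $g'$ are covered by $O(1)$ clusters containing $g'$. By (i), those other than $\cQ$ do not contain $g$, so each has only $O(\sqrt r)$ lines linked with $g$. Hence, for almost all $w\in g'$, the lines through $w$ that differ from $g'$ and are linked with $g$ are exactly the $\tau-1$ other lines of $\cQ$, and each has $\psi(g,\cdot)=\alpha$. Lemma \ref{lem:link} (ii) gives $\psi(g,g')+(\tau-1)\alpha=c$.

(iii) Suppose that $h\notin\cQ$ contains distinct $x,w\in Q$. Take $g\in\cQ$ through $x$, so $w\notin g$. By (ii), the lines of $\cQ$ through $w$ already contribute $c$ to the sum in Lemma \ref{lem:link} (ii). But $h$ meets $g$ and contributes as well.
\end{proof}

\begin{lem}\label{lem:type}
For each cluster, either $\alpha=\tau$ and $Q$ induces a Steiner graph of degree $\tau$, or $\alpha=\tau-1$ and $(Q,\cQ)$ is a net of degree $\tau$.
\end{lem}
\begin{proof}
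Let $P$ be the $(0,1)$-matrix indexed by $\cQ$ with $P_{gg'}=1$ when $g,g'$ meet, and let $P_g$ be its column $g$. We have $\|P_g\|^2=(\tau-1)r+O(1)$. For $g\ne g'$, the edges between $g\setminus g'$ and $g'\setminus g$ lie on lines of $\cQ$ by Lemma \ref{lem:exact} (iii). So Lemma \ref{lem:exact} (ii) gives, for \emph{all} $g\ne g'$,
\begin{align}
(P_g,P_{g'})&=(\alpha-P_{gg'})r+O(\sqrt r),\label{eq:P1}\\
\|P_g-P_{g'}\|^2&=2(\tau-1-\alpha+P_{gg'})r+O(\sqrt r).\label{eq:P2}
\end{align}

If $\alpha=\tau$, then \eqref{eq:P2} forces any two lines of $\cQ$ to meet. So the vertices of $Q$ are the blocks of a Steiner system on the point set $\cQ$.

If $\alpha=\tau-1$, then \eqref{eq:P2} is $O(\sqrt r)$ for disjoint lines and exceeds $r$ for lines that meet. So being equal or disjoint is an equivalence relation on $\cQ$. By \eqref{eq:size}, $|\cQ|=\tau r+O(\sqrt r)$ and each class has $r+O(\sqrt r)$ members, so there are $\tau$ classes. Each vertex of $Q$ is on one line of each class. The size of a line equals the size of every class not containing it. Since $c\ge3$ gives $\tau\ge3$, all these sizes agree and we have a net.

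It remains to exclude $\alpha\le\tau-2$, which we do by an approximate version of the absolute bound. By \eqref{eq:P1}, $(P+rI)P$ differs from a multiple of the all-ones matrix by a matrix whose columns have norm $O(r)$. Thus $\|(P+rI)(P_g-P_{g'})\|=O(r)$. Let $U$ be spanned by the eigenvectors of $P$ with eigenvalue below $-r/2$. Then $\dim U=O(1)$, because $\operatorname{tr}P^2=O(r^2)$, and each $P_g-P_{g'}$ is within distance $O(1)$ of $U$. By \eqref{eq:P2}, the projections of the columns $P_g$ to $U$ are at mutual distance at least $\sqrt r$. They lie in a ball of radius $O(\sqrt r)$, so $|\cQ|=O(1)$. This is a contradiction.
\end{proof}

\begin{proof}[\rm\textbf{Proof of Theorem \ref{thm:quads}}]
Two vertices at distance $2$ lie on two lines that meet. These lines lie in a cluster $\cQ$ by Lemma \ref{lem:cluster}. By Lemmas \ref{lem:exact} (iii) and \ref{lem:type}, $Q$ induces a Steiner or Latin square graph in which non-adjacent vertices already have $\alpha\tau=c$ common neighbors. So $Q$ is convex. The numbers $\tau^2$ and $\tau(\tau-1)$, for $\tau\ge2$, are all distinct. Hence $c$ determines $\alpha$ and $\tau$.
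\end{proof}

We call the sets $Q$ \emph{quads}. Note that $\alpha\ge2$.

\begin{lem}\label{lem:quads}
\begin{enumerate}
\item Two meeting lines lie in exactly one quad. So do two vertices at distance $2$, and so do a line and a vertex at distance $1$ from it.
\item Two distinct quads intersect in a line or in at most one vertex.
\item A vertex off a line has $0$ or $\alpha$ neighbors on it. The neighbors in a quad $Q$ of a vertex $z\notin Q$ form a clique.
\item The lines through a vertex $x$, as \emph{points}, and the quads through $x$, as \emph{blocks}, form a linear space $\Sigma_x$ with $t$ points and blocks of size $\tau$. If $t=\tau$, then $\Gamma$ is a single quad.
\end{enumerate}
\end{lem}
\begin{proof}
For two meeting lines, (i) follows from Lemmas \ref{lem:cluster} and \ref{lem:exact} (i). The other cases reduce to this one by convexity and Lemma \ref{lem:exact} (iii). By (i), the intersection of two distinct quads is a clique. It contains the line through any two of its vertices, and it contains at most one line. This gives (ii). The first part of (iii) holds inside a quad, and the second is convexity. Finally, (iv) follows from (i) and the connectedness of $\Gamma$.
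\end{proof}

\section{Proof of Theorem \ref{thm:steiner}}\label{sec:steiner}

Here $\alpha=\tau$, and by Lemma \ref{lem:quads} (iv) we may assume $t>\tau$. We use the following recognition theorem.

\begin{thm}[{Numata, Cohen, Cooperstein; see \cite[Theorem 9.3.8]{BCN}}]\label{thm:ncc}
Let $\Delta$ be a finite connected graph with the following two properties.
\begin{enumerate}
\item The common neighbors of any two vertices at distance $2$ induce a grid $K_i\mathbin{\square}K_j$ with $i,j\ge2$.
\item The common neighbors of any three pairwise non-adjacent vertices form a coclique.
\end{enumerate}
Then $\Delta$ is a complete graph, a Johnson graph, a Grassmann graph, or a quotient of some $J(2m,m)$ that is locally $K_m\mathbin{\square}K_m$.
\end{thm}

The next lemma is the dual Pasch axiom.

\begin{lem}\label{lem:pasch}
If $w,w'$ are distinct vertices of a line $f$, then their common neighbors off $f$ form a clique.
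\end{lem}
\begin{proof}
Let $x,y$ be two of these neighbors, and let $Q$ be the quad containing $f$ and $x$. If $y\notin Q$, put $z=y$. Otherwise choose another quad $R$ on $f$, which exists as $t>\tau$, and a common neighbor $z\in R\setminus f$ of $w$ and $w'$, which exists as $\alpha\ge2$. In both cases $z\notin Q$, so $C=\Gamma_1(z)\cap Q$ is a clique containing $w$ and $w'$.

Let $g\ne f$ be a line of $Q$ through $w$. The $\alpha$ vertices of $C\cap g$ are adjacent to $w'$, so they are all the neighbors of $w'$ on $g$. Thus $C$ contains every common neighbor of $w,w'$ in $Q\setminus f$. Hence $x\in C$, and either $y=z$ or $y\in C$.
\end{proof}

\begin{proof}[\rm\textbf{Proof of Theorem \ref{thm:steiner}}]
Let $d(x,y)=2$. In the quad containing $x$ and $y$, let $f_1,\dots,f_\tau$ be the lines through $x$ and $g_1,\dots,g_\tau$ the lines through $y$. The common neighbors are the vertices $f_i\cap g_j$. Suppose that two of them, with different $i$ and different $j$, are adjacent. The line joining them contains neither $x$ nor $y$, so $x\sim y$ by Lemma \ref{lem:pasch}, which is false. Hence the common neighbors induce $K_\tau\mathbin{\square}K_\tau$.

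By Lemma \ref{lem:pasch}, the common neighbors of two adjacent vertices are covered by two cliques. This gives property (ii) of Theorem \ref{thm:ncc}. A graph that is locally $K_m\mathbin{\square}K_m$ has $k=m^2$ and $a=2m-2$, which violates $(H_M)$ for large $k$. So $\Gamma$ is a Johnson or Grassmann graph. Those of diameter $2$ are Steiner graphs.
\end{proof}

\section{Proof of Theorem \ref{thm:net}}\label{sec:net}

Here the quads are nets. Put $q=\alpha=\tau-1\ge2$, which is not yet known to be a prime power. We may again assume $t>\tau$. Lines that meet have equal size, so all lines have one size $s>t$. Two lines are \emph{parallel} if they are disjoint and lie in a common quad.

Our aim is close to Sprague's theorem \cite{Spr} on geometries whose planes are nets. His axioms exclude proper quotients, so we argue directly. We use the universal cover with respect to triangles, an idea found in \cite{MS,GK}.

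\subsection{The local geometry}

Suppose that a vertex $z$ outside a quad $Q$ has a neighbor in $Q$. By Lemma \ref{lem:quads} (iii), the clique $\Gamma_1(z)\cap Q$ meets each line of $Q$ in $0$ or $q$ vertices. So it has $1+(q+1)(q-1)=q^2$ vertices. It is an affine plane of order $q$, whose parallel classes are induced by those of $Q$.

For $x\sim x'$ and a line $h$ through $x$, let $\pi_{xx'}(h)$ be the unique line through $x'$ that is equal or parallel to $h$. Then $\pi_{xx'}$ is a bijection with inverse $\pi_{x'x}$. It fixes the point $xx'$, and it maps the blocks of $\Sigma_x$ through this point to blocks of $\Sigma_{x'}$.

\begin{lem}\label{lem:flat}
Every triangle $x,x',x''$ satisfies $\pi_{x'x''}\pi_{xx'}=\pi_{xx''}$.
\end{lem}
\begin{proof}
Let $h\ni x$. The two sides agree on $h$ if $h,x',x''$ lie in one quad. Otherwise the quad $Q$ containing $h,x'$ and the quad $R$ containing $h,x''$ are distinct, and $Q\cap R=h$. Put $h'=\pi_{xx'}(h)$. Let $Y$ be the set of vertices of $R\setminus h$ with a neighbor on $h'$, so $x''\in Y$.

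Each vertex of $h'$ has $q^2-q$ neighbors in $R\setminus h$, and each vertex of $Y$ has $q$ neighbors on $h'$. Thus $|Y|=(q-1)s$.

Each vertex of $Y$ lies in exactly one quad $R'\ne Q$ on $h'$. For any quad $R'\ne Q$ on $h'$, the set $R\cap R'$ misses $Q$ and is therefore contained in $Y$. So $Y$ is partitioned into fewer than $t$ sets $R\cap R'$, each a single vertex or a line. Since $s$ divides $|Y|$ and $s>t$, all of them are lines. The one through $x''$ is parallel to $h$ in $R$ and to $h'$ in $R'$, as required.
\end{proof}

\begin{lem}\label{lem:proj}
Each $\Sigma_x$ is a projective space of order $q$ and rank $D\ge3$, and each $\pi_{xx'}$ is an isomorphism.
\end{lem}
\begin{proof}
Let $f=xx'$, and let $L$ be a block of $\Sigma_x$ not containing $f$, given by the quad $Q$. Let $\Pi=\Pi(f,L)$ be the union of the blocks joining $f$ to the points of $L$. It has $q^2+q+1$ points. Put $\Pi'=\pi_{xx'}\Pi$ and $L'=\pi_{xx'}L$.

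Consider the affine plane $A=\Gamma_1(x')\cap Q$. The $q^2$ lines $x'z$ with $z\in A$ are distinct, and the $q+1$ lines in $L'$ miss $Q$. Let $\ell$ be a line of $Q$ that meets $A$. The quad containing $\ell$ and $x'$ is a block of $\Sigma_{x'}$. This block consists of the $q$ lines $x'z$ with $z\in\ell\cap A$ and the parallel to $\ell$ through $x'$. By Lemma \ref{lem:flat}, that parallel is $\pi_{xx'}(h)$, where $h\in L$ is equal or parallel to $\ell$.

So these $q^2+q$ blocks, together with the set $L'$, form the projective completion of $A$. The blocks through $f$ show that its point set is $\Pi'$. Therefore
\begin{equation}\label{eq:plane}
\text{any two points of $\Pi'$, not both in $L'$, lie in a block contained in $\Pi'$.}
\end{equation}
Choose two of these blocks, $L_1\ne L_2$, that do not contain $f$. Then $\Pi(f,L_i)=\Pi'$. Apply \eqref{eq:plane} with $x,x'$ interchanged and $L_i$ in place of $L$. Since $|L_1\cap L_2|\le1$, any two points of $\Pi$ lie in a block contained in $\Pi$. So $\Pi$ is a projective plane.

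Thus any point and block of $\Sigma_x$ lie in a projective plane. This gives the Veblen--Young axiom, and $D\ge3$ because $t>q+1$. The same conclusion at $x'$ shows that $\Pi'=\Pi(f,L_1)$ is a projective plane. Its one remaining block must be $L'$.
\end{proof}

\subsection{The universal cover}

Fill in all triangles of $\Gamma$, and let $\widetilde\Gamma$ be the graph of the universal cover of the resulting complex. We do not yet know that $\widetilde\Gamma$ is finite.

Each quad is simply connected. Indeed, it has diameter $2$, so it suffices to contract its quadrangles and pentagons. The common neighbors of two non-adjacent vertices induce a graph containing $K_\tau\mathbin{\square}K_\tau$ minus a transversal as a spanning subgraph. This is connected for $\tau\ge3$, which contracts the quadrangles. A vertex of a pentagon has a neighbor on the line through the opposite edge, or lies on it, so the pentagon decomposes into shorter closed walks.

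Consequently lines and quads lift isomorphically to $\widetilde\Gamma$. There, two meeting lines still lie in a quad, quads are still convex, and a line with two vertices in a quad belongs to it. Every closed walk of length at most $4$ in $\Gamma$ is contractible. Hence
\begin{equation}\label{eq:deck}
\Gamma=\widetilde\Gamma/\Lambda\quad\text{for an admissible group }\Lambda.
\end{equation}

We now work in $\widetilde\Gamma$. By Lemmas \ref{lem:flat} and \ref{lem:proj} and simple connectivity, all the spaces $\Sigma_x$ can be identified with one projective space $\Sigma$, compatibly with the maps $\pi_{xx'}$. So each line, and each edge on it, has a \emph{label} in $\Sigma$. Each vertex $x$ lies on one line $x^p$ with each label $p$. The parallel classes of a quad are labeled by the points of a block. Angle brackets denote spans in $\Sigma$.

Fix a point $p$. Let $xy$ be an edge with label $u\ne p$, and let $v\in\langle p,u\rangle\setminus\{p\}$. The lines $x^p,y^p$ are parallel in a quad with labels $\langle p,u\rangle$. Let $\rho^v_{xy}:x^p\to y^p$ be the bijection along the lines with label $v$.

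\begin{lem}\label{lem:prism}
Let $xyz$ be a triangle whose edges have three distinct labels on a block $L\not\ni p$. Let $L'\not\ni p$ be a block of the plane $\langle p,L\rangle$. Let $v_1,v_2,v_3\in L'$ be the projections from $p$ of the labels of $xy,yz,xz$. Then $\rho^{v_2}_{yz}\rho^{v_1}_{xy}=\rho^{v_3}_{xz}$.
\end{lem}
\begin{proof}
Take $x'\in x^p$, and put $y'=\rho^{v_1}_{xy}x'$ and $z'=\rho^{v_3}_{xz}x'$. The quad $R$ containing $y^p,z^p$ has labels $\langle p,v_2\rangle$. The edge $x'y'$ has label $v_1\notin\langle p,v_2\rangle$, so $x'\notin R$. Convexity gives $y'\sim z'$. The label of $y'z'$ lies in $\langle p,v_2\rangle$ and in $\langle v_1,v_3\rangle=L'$, so it is $v_2$.
\end{proof}

\begin{lem}\label{lem:theta}
Let $H\not\ni p$ be a hyperplane of $\Sigma$. All lines with label $p$ can be identified with one $s$-set $W$ so that every map $\rho^v_{xy}$ with $v\in H$ is the identity. Let $\theta(x)\in W$ be the element corresponding to $x\in x^p$. Then $\theta$ is constant on lines with label in $H$ and bijective on all other lines.
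\end{lem}
\begin{proof}
To an edge $xy$ with label $u\ne p$, attach the map $\rho^v_{xy}$ with $v=\langle p,u\rangle\cap H$. To an edge with label $p$, attach the identity. These maps compose to the identity around every triangle $xyz$. This is clear if the triangle and $x^p$ lie in one quad. Otherwise it is Lemma \ref{lem:prism} with $L'=\langle p,L\rangle\cap H$.

Simple connectivity now gives the identifications. In a quad with labels $\langle p,u\rangle$, the fibers of $\theta$ are the lines with label $\langle p,u\rangle\cap H$. This proves the last statement.
\end{proof}

\begin{lem}\label{lem:trans}
There is a group $T_p$ of label-preserving automorphisms of $\widetilde\Gamma$ that fixes every line with label $p$ and acts regularly on it.
\end{lem}
\begin{proof}
Keep $H,W,\theta$ from Lemma \ref{lem:theta}. For an edge $xy$ with label $u\ne p$, view $\rho_{xy}:=\rho^u_{xy}$ as a permutation of $W$, and put $\rho_{xx}=1$. Then $\rho_{xy}\theta(x)=\theta(y)$, and $\rho_{xy}=1$ if $u\in H$. By Lemma \ref{lem:prism} with $L'=L$, these permutations multiply to $1$ around each triangle in a quad whose labels avoid $p$. So they do around each closed walk in such a quad.

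For $u\notin H\cup\{p\}$, put $S(x,u)=\{\rho_{xy}:y\in x^u\}$. This set depends only on $x^p$ and $u$. It contains exactly one permutation taking $\theta(x)$ to any given element of $W$. We show that it depends on neither $x$ nor $u$.

First let $u,u'\notin H$ be distinct, with $p\notin\langle u,u'\rangle$. For $y\in x^u\setminus\{x\}$, choose $y'\in x^{u'}$ so that $yy'$ has label $\langle u,u'\rangle\cap H$. Then $\rho_{xy}=\rho_{xy'}$, so $S(x,u)=S(x,u')$. If $p,u,u'$ lie on one block, pass through a point outside both $H$ and that block, which exists as $D\ge3$. So we may write $S(x)$ for $S(x,u)$.

Next let $xx'$ have label $v\in H$, and choose $u$ outside $H\cup\langle p,v\rangle$. For $y\in x^u$, let $y'$ be the vertex $y^v\cap(x')^u$. The closed walk $x,y,y',x'$ gives $\rho_{xy}=\rho_{x'y'}$, so $S(x)=S(x')$. Edges with labels in $H\cup\{p\}$ connect $\widetilde\Gamma$, since every edge lies in a quad with labels $\langle p,u\rangle$ for some $u$. Hence $S=S(x)$ does not depend on $x$.

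For $y,z\in x^u$ we have $\rho_{yz}\rho_{xy}=\rho_{xz}$. So $S$ is a regular permutation group on $W$, and it contains all $\rho_{xy}$. Its centralizer in $\operatorname{Sym}(W)$ is also regular. Let this centralizer act on all lines with label $p$ through the identifications with $W$. It commutes with every $\rho_{xy}$, so it maps edges to edges with the same label. This is $T_p$.
\end{proof}

\begin{lem}\label{lem:group}
The groups $T_p$ generate an abelian group $T$ that acts regularly on $\widetilde\Gamma$. Write $T$ additively, and put $T_U=\sum_{p\in U}T_p$ for a subspace $U$ of $\Sigma$. Then
\[
|T_U|=s^{\operatorname{rank}U},\qquad T_{\langle U,U'\rangle}=T_U+T_{U'},\qquad T_{U\cap U'}=T_U\cap T_{U'}.
\]
\end{lem}
\begin{proof}
Let $\gamma\in T_p$ and $\gamma'\in T_{p'}$, with $p\ne p'$. Both $\gamma\gamma'x$ and $\gamma'\gamma x$ lie on the lines $(\gamma x)^{p'}$ and $(\gamma'x)^p$. So $T_p$ and $T_{p'}$ commute.

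Let $p,p',p''$ be distinct points of a block $L$, let $\gamma\in T_p$, and fix a vertex $x$. In the quad through $x$ with labels $L$, we find $\delta\in T_{p'}T_{p''}$ with $\delta x=\gamma x$. Then $\delta^{-1}\gamma$ fixes $x$ and commutes with every $T_u$ for $u\notin L$. These groups generate a transitive group, because each edge with label in $L$ lies in a triangle whose other two labels are outside $L$. Hence $\gamma=\delta$.

So $T_p\le T_{p'}T_{p''}$, and the latter group centralizes $T_p$. Thus $T$ is abelian and transitive, hence regular. The same inclusion gives $T_{\langle U,p\rangle}=T_U+T_p$. If $p\notin U$, choose a hyperplane $H\supseteq U$ not containing $p$. The function $\theta$ of Lemma \ref{lem:theta} is constant on $T_U$-orbits and injective on $T_p$-orbits, so this sum is direct. The first two formulas follow by induction, and the third by comparing orders.
\end{proof}

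It remains to introduce coordinates, which we do by the classical von Staudt constructions.

\begin{proof}[\rm\textbf{Proof of Theorem \ref{thm:net}}]
By Lemma \ref{lem:group}, $\widetilde\Gamma$ is the Cayley graph of $T$ with connection set $\bigcup_pT_p\setminus\{0\}$. Choose a basis $p_1,\dots,p_D$ of $\Sigma$ and a point $p_0$ in no coordinate hyperplane. Then $T=\bigoplus_iT_{p_i}$, and each coordinate projection of each $T_p$ is zero or bijective. Using $T_{p_0}$, identify all $T_{p_i}$ with one abelian group $W$, so that $T=W^D$ and $T_{p_0}$ is the diagonal.

For $\bv=\sum_iv_i\be_i\in\operatorname{End}(W)^D$, put $[\bv]=\{(v_1w,\dots,v_Dw):w\in W\}$. Every $T_p$ has the form $[\bv]$, with each $v_i$ zero or invertible and some $v_i=1$. For $i\ne j$, let $F_{ij}$ be the set of all $\xi$ such that $[\be_i+\xi\be_j]$ is some $T_p$. Then $|F_{ij}|=q$.

By Lemma \ref{lem:group}, any subgroup of order $s$ obtained from the $T_p$ by sums and intersections is again some $T_p$. We apply this three times.

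First, if $[\bv]=T_p$ and $v_i=1$, then
\[
\Bigl([\bv]+\sum_{l\ne i,j}[\be_l]\Bigr)\cap([\be_i]+[\be_j])=[\be_i+v_j\be_j].
\]
So $v_j\in F_{ij}$. Taking $p=p_0$ gives $1\in F_{ij}$.

Second, for distinct $i,j,l$, $\xi\in F_{ij}$ and $\eta\in F_{jl}$,
\[
([\be_i+\xi\be_j]+[\be_j+\eta\be_l])\cap([\be_i]+[\be_l])=[\be_i-\eta\xi\be_l].
\]
So $-F_{jl}F_{ij}\subseteq F_{il}$. Hence all these sets contain $-1$, and therefore $F_{ij}\subseteq F_{il}$ and $F_{jl}\subseteq F_{il}$. They have equal size, so they all equal one set $F$, which is closed under multiplication.

Third, for $\xi,\eta\in F$,
\begin{align*}
([\be_1+\xi\be_2]+[\be_3])\cap([\be_1+\eta\be_3]+[\be_2])&=[\be_1+\xi\be_2+\eta\be_3],\\
([\be_1+\xi\be_2+\eta\be_3]+[\be_2-\be_3])\cap([\be_1]+[\be_2])&=[\be_1+(\xi+\eta)\be_2].
\end{align*}
So $F$ is closed under addition.

Thus $F$ is a finite ring without zero divisors, and $F=\mathbb F_q$ by Wedderburn's theorem. Then $W=\mathbb F_q^e$, with $e\ge D$ because $s>t\ge q^{D-1}$. Every $T_p$ is $[\bv]$ for a nonzero $\bv\in F^D$. There are $(q^D-1)/(q-1)$ such subgroups and equally many points $p$, so all of them occur. The connection set is therefore the set of $D\times e$ matrices of rank $1$. Hence $\widetilde\Gamma=\Bil_q(D\times e)$, and \eqref{eq:deck} completes the proof.
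\end{proof}

\begin{proof}[\rm\textbf{Proof of Theorem \ref{thm:main}}]
Apply Theorem \ref{thm:kgyy}. Suppose first that $n-k-1\le\frac{(\lambda-1)^2}4+1$. The complement of $\Gamma$ has bounded valency, and any two non-adjacent vertices of the complement have $n-2k+a$ common neighbors in it. For large $n$ this number must be $0$. So the complement is a disjoint union of cliques, and $\Gamma$ is complete multipartite.

Otherwise $c\le\lambda^2(\lambda-1)$. By interlacing, $\Gamma$ has no induced $K_{1,\lambda^2+1}$. A maximal coclique in $\Gamma_1(x)$ then shows that $k\le\lambda^2(a+1)$. So $\Gamma$ satisfies $(H_M)$ with $M=\lambda^3$, and Theorems \ref{thm:quads}, \ref{thm:steiner} and \ref{thm:net} apply.
\end{proof}

\begin{proof}[\rm\textbf{Proof of Corollary \ref{cor}}]
(i) In cases (iii) and (iv) of Theorem \ref{thm:main} we have $c\le(q+1)^2$ and $t\ge q^2+q+1$, where $q=1$ for Johnson graphs. Lemma \ref{lem:lines} gives $t\le\lambda$. Hence $c\le\lambda+q<\lambda+\sqrt\lambda$.

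(ii) As $N\to\infty$, the ratio $k/(a+1)$ for $J_q(N,D)$ tends to $(q^D-1)/(q-1)$, while $c=(q+1)^2$. So a connected amply regular graph with these parameters satisfies $(H_M)$ for a fixed $M$, and has $t=(q^D-1)/(q-1)>q+1=\tau$. It is not a Steiner graph, since these have $t=\tau$, and it is not a Johnson graph, since $c>4$. By Theorem \ref{thm:steiner} it is a Grassmann graph. The values of $c$, $t$ and $k$ determine its parameters $q$, $D$ and $N$.
\end{proof}

\end{document}
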